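\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\title{The Sharp Computational Threshold for Robust Subspace Recovery and Dual Principal Component Pursuit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of finding a $d$-dimensional subspace of $\R^n$ that contains a fraction $\alpha$ of a given set of points. This is the task behind robust subspace recovery (RSR) and dual principal component pursuit (DPCP). Efficient algorithms are known when $\alpha>d/n$. Hardt and Moitra used the Small Set Expansion Hypothesis to argue that this threshold cannot be lowered when $d/n$ is small, and they asked whether hardness follows from a standard assumption. We show that the threshold is sharp for every fixed ratio $d/n\in(0,1)$, unless NP has randomized subexponential-time algorithms. Our contribution has three parts. First, we give a product construction for bipartite graphs that moves the hardness of bipartite expansion, due to Khot and Saket, to the exact boundary of what maximum flow can detect. Second, we deduce that for any fixed $\alpha<d/n$, no quasi-polynomial-time algorithm can distinguish a dataset having such a subspace from a dataset in general position. In particular, none can find even one vector orthogonal to $n$ of the points. Third, under the same assumption, we obtain optimal inapproximability results for balanced bicliques and for precedence-constrained scheduling on one machine.
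\end{abstract}

\section{Introduction}
Fitting a subspace to data that contain outliers is a basic task in statistics and computer vision~\cite{LM18}. In its noiseless form, known as robust subspace recovery (RSR), we are given a matrix $\bm Y=[\bm y_1,\ldots,\bm y_p]\in\R^{n\times p}$. At least $\alpha p$ of its columns, the inliers, lie in an unknown subspace $\mathcal S$ of dimension $d$, and the goal is to find such a subspace. Since a normal vector of $\mathcal S$ is orthogonal to every inlier, this leads to
\begin{equation}\label{eq:l0}
\min_{\bm x\in\R^n}\ \|\bm Y^\top\bm x\|_0\quad\text{s.t.}\quad\|\bm x\|_2=1,
\end{equation}
where $\|\cdot\|_0$ counts nonzero entries. The known efficient methods come with two kinds of guarantees.
\begin{itemize}
\item {\bf Guarantees based on how the data are spread.} Dual principal component pursuit (DPCP)~\cite{TV18,Zhu18} replaces $\|\cdot\|_0$ in~\eqref{eq:l0} by the $\ell_1$ norm. Chen et al.~\cite{CDMS20} solve the resulting problem by a manifold proximal point algorithm, which converges locally at a quadratic rate on sharp instances, and they extract the normals of $\mathcal S$ one at a time. Lerman et al.~\cite{LLMZ25} prove global convergence of a reweighted least squares method for a related formulation. Such methods can tolerate many outliers, but their recovery guarantees require metric or statistical conditions on the data. The same is true of the smoothed analysis in~\cite{BCPV19}.
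\item {\bf Guarantees based on counting.} Hardt and Moitra~\cite{HM13} recover $\mathcal S$ in polynomial time, under a general position condition, whenever
\begin{equation}\label{eq:thr}
\alpha>d/n.
\end{equation}
Tyler's M-estimator succeeds in the same range~\cite{Zhang16}; see~\cite{LZ26} for a recent study of its phase transition. Even without general position, \eqref{eq:thr} allows one to find a subspace that holds more than its share of the points (Proposition~\ref{prop:easy}).
\end{itemize}

\subsection{Motivations for this Work}
A central question about all these methods is how many outliers can be tolerated efficiently. In particular, can any algorithm go below the threshold~\eqref{eq:thr} without assumptions on the spread of the data?

The main evidence that it cannot is a reduction of Hardt and Moitra~\cite{HM13} from the Small Set Expansion problem~\cite{RS10}. This evidence has three limitations. First, it relies on a conjecture about one specific graph problem. Second, that conjecture supplies hard instances only for a small ratio $d/n$ that depends on the desired accuracy, whereas DPCP is designed for subspaces of high relative dimension. Third, the reduction controls only the subspaces of dimension $d$ in its negative instances. Hardt and Moitra pose it as an open question to base the hardness of RSR with $d<n-1$ on standard assumptions, and their theorem is still the one quoted for this purpose in~\cite{LZ26}.

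The known NP-hardness results address other regimes. That of Khachiyan~\cite{Kh95} concerns $d=n-1$. Bhattiprolu et al.~\cite{BGLR25} and Hair and Sahai~\cite{HS26} prove strong inapproximability results for the sparsest vector in a subspace. These results exhibit one hidden linear relation, which corresponds to a hidden hyperplane. To reach~\eqref{eq:thr} at a constant ratio $d/n$, one must hide a linear number of relations and lose only a small fraction of them.

\subsection{Our Contributions}
We work under the following assumption, which is implied by the randomized Exponential Time Hypothesis.
\begin{hypothesis}\label{hyp}
For some $\eta>0$, no bounded-error randomized algorithm decides SAT instances of size $m$ in time $O(2^{m^\eta})$.
\end{hypothesis}
Our results are as follows.
\begin{enumerate}
\item We give a polynomial-time amplification of bipartite vertex expansion (Theorem~\ref{thm:amp}). Its input is the hard problem of Khot and Saket~\cite{KS16}, in which the planted set may be far smaller than its neighborhood. In its output, the planted sets have every density, and each is almost as large as its neighborhood. This is the main new step. Its analysis is a short coupling argument.

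\item We prove that~\eqref{eq:thr} is the exact computational threshold for every fixed $d/n\in(0,1)$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:sharp}). The number of points can be any fixed multiple of $n$, so the inliers may outnumber $d$ by any constant factor. The negative instances are in general position, so the lower bound also covers algorithms that return a subspace of larger dimension or with fewer inliers. This answers the question of Hardt and Moitra and removes all three limitations above.

\item We derive optimal hardness results for balanced bicliques and for single-machine scheduling with precedence constraints (Corollary~\ref{cor:ext}). The earlier proofs known to us assume the Small Set Expansion Hypothesis~\cite{Man18} or a strengthened Unique Games Conjecture~\cite{BK09}.
\end{enumerate}

Several ideas come from earlier work. Passing to tuples that contain a planted vertex with constant probability is due to Raghavendra, Steurer, and Tulsiani~\cite{RST12}, and Manurangsi~\cite{Man18} applied their construction to bicliques. Those reductions need the planted set to keep almost all of its edges, a property that the instances of~\cite{KS16} do not provide. The few extra coordinates that replace this property here are suggested by the boosters in the sharp threshold theorems of Friedgut and Bourgain~\cite{Fr99}. Steering a product distribution into a set by means of conditional probabilities is in the spirit of~\cite{EMM20}. Encoding a graph by vectors with random coefficients is classical and is also used in~\cite{HM13}.

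\subsection{Organization and Notation}
Section~\ref{sec:graph} presents the graph construction, and Section~\ref{sec:rsr} applies it to RSR. Section~\ref{sec:ext} gives the two further applications, and Section~\ref{sec:conc} lists what remains open. The longer proofs are in the appendices.

A bipartite graph $G$ has a left side $V$ and a right side $U$. For a subset $S$ of either side, $N(S)$ is its set of neighbors and $\nu(S)$ is its \emph{density}, i.e., the fraction of that side that it occupies. The columns of $\bm Y\in\R^{n\times p}$ are in \emph{general position} if any $n$ of them are linearly independent. \emph{Quasi-polynomial time} means time $2^{(\log s)^{O(1)}}$ on inputs of $s$ bits, and all algorithms may be randomized with bounded error.

\section{A Product Construction for Bipartite Graphs}\label{sec:graph}
We need three properties of bipartite graphs.
\begin{definition}\label{def}
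A bipartite graph is
\begin{itemize}
\item \emph{$(\sigma,\gamma)$-expanding} if $\nu(N(S))\ge1-\gamma$ for every $S\subseteq V$ with $\nu(S)\ge\sigma$;
\item \emph{$(\beta,\gamma)$-contracting} if $\nu(N(S))\le\gamma$ for some $S\subseteq V$ with $\nu(S)\ge\beta$;
\item \emph{$\eps$-tight} if $V$ can be ordered so that $\nu(N(S))\le\nu(S)+\eps$ for every initial segment $S$.
\end{itemize}
\end{definition}
The first two properties are preserved if every vertex on one side is replaced by the same number of copies. Indeed, a set of copies of density at least $\sigma$ comes from a set of original vertices of density at least $\sigma$.

A set with $\nu(N(S))<\nu(S)$, if there is one, can be found by a maximum flow computation. Thus, an $\eps$-tight graph has sets that just fail to be detectable in this way. It is the combinatorial counterpart of a dataset just below the threshold~\eqref{eq:thr}.

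Our starting point is the following theorem, which we state in terms of the underlying reduction. It is the only hardness result that we use.
\begin{fact}[Khot and Saket~\cite{KS16}]\label{fact:KS}
For all constants $\tau,\gamma,\eta>0$, there are a constant $\beta>0$ and a reduction, running in time $2^{O(m^\eta)}$, that maps a SAT instance of size $m$ to a bipartite graph $G$. If the instance is satisfiable, then $G$ is $(\beta,\gamma)$-contracting. Otherwise, $G$ is $(\tau\beta,\gamma)$-expanding.
\end{fact}
Fact~\ref{fact:KS} gives no lower bound on $\beta/\gamma$. Used directly, it therefore says nothing about inlier fractions near $d/n$. We close this gap as follows.

Let $\eps\in(0,1/2]$ be such that $1/\eps$ is an integer, and set
\begin{equation}\label{eq:par}
\theta=\frac{\eps^2}{16},\quad
\Lambda=\frac{8}{\eps^2},\quad
k=\left\lceil\frac{\ln\Lambda}{\ln(1+\theta)}\right\rceil+1,\quad
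\gamma=\frac{\eps}{4k},\quad
\tau=\frac{\eps^5}{256}.
\end{equation}
These constants depend only on $\eps$. Given $\beta\in(0,1]$, define the integers
\begin{equation}\label{eq:R}
R=\eps^{-1}\lceil1/\beta\rceil,\qquad R'=(1+\eps)R,
\end{equation}
so that $1/\eps\le R\beta\le2/\eps$. Given $G$, we first copy its left vertices, if necessary, to ensure that $|V|\ge4R/\eps$. We then define a bipartite graph $G^+$ with sides
\[
V^+=V^R,\qquad U^+=V^{R'}\times U^k.
\]
A vertex $x=(x_1,\ldots,x_R)\in V^+$ is adjacent to $(v,w)\in U^+$ if and only if
\begin{equation}\label{eq:adj}
\{x_1,\ldots,x_R\}\subseteq\{v_1,\ldots,v_{R'}\}\cup N(\{w_1,\ldots,w_k\}),
\end{equation}
where the neighborhood on the right is taken in $G$. We call $v_1,\ldots,v_{R'}$ the \emph{samples} and $w_1,\ldots,w_k$ the \emph{hints}. For fixed $\eps$ and $\beta$, the graph $G^+$ can be built in polynomial time.

\begin{theorem}\label{thm:amp}
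With the parameters in~\eqref{eq:par} and~\eqref{eq:R}, the following hold.
\begin{enumerate}
\item[(a)] If $G$ is $(\beta,\gamma)$-contracting, then $G^+$ is $\eps$-tight.
\item[(b)] If $G$ is $(\tau\beta,\gamma)$-expanding, then $G^+$ is $(\eps,\eps)$-expanding.
\end{enumerate}
\end{theorem}

\subsection{Analysis of the Construction}
Part (a) rests on a simple observation. If $x$ contains a vertex of the contracting set, then every neighbor of $x$ either has that vertex among its samples or has a hint adjacent to the contracting set. The first event is only slightly more likely for $R'$ samples than for $R$, and the second has probability at most $k\gamma$. The details are in Appendix~\ref{app:a}.

For part (b), fix $B\subseteq V^R$ with $\nu(B)\ge\eps$. We must show that most choices of samples and hints allow us to assemble an element of $B$. For $0\le i\le R$, let $M(x_1,\ldots,x_i)$ be the probability that a uniformly random completion of $(x_1,\ldots,x_i)$ lies in $B$. Algorithm~\ref{alg} chooses the entries one at a time. If many vertices would increase $M$ by a factor greater than $1+\theta$, it uses a hint to reach one of them. This can happen only a bounded number of times. Otherwise, the next entry of a random element of $B$ is nearly uniform, and rejection sampling produces it with little waste.

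\begin{algorithm}[ht]
\caption{Assembling an Element of $B$ from Samples and Hints}\label{alg}
\begin{algorithmic}[1]
\STATE Input: $B\subseteq V^R$, samples $v_1,v_2,\ldots\in V$, hints $w_1,\ldots,w_k\in U$. Set $b=0$.
\FOR{$i=1,\ldots,R$}
\STATE Let $\rho(z)=M(x_1,\ldots,x_{i-1},z)/M(x_1,\ldots,x_{i-1})$ and $Z=\{z\in V\mid\rho(z)>1+\theta\}$.
\IF{$\nu(Z)\ge\tau\beta$}
\STATE Increase $b$ by one. If $w_b$ has a neighbor in $Z$, let $x_i$ be such a neighbor; otherwise fail.\label{line:hint}
\ELSE
\STATE Read unused samples in order, accepting a sample $z$ with probability $\min\{\rho(z)/(1+\theta),1\}$. Let $x_i$ be the first accepted sample.\label{line:sample}
\ENDIF
\STATE If $(1+\theta)^b/M(x_1,\ldots,x_i)>\Lambda$, fail.\label{line:pot}
\ENDFOR
\STATE Output: $x=(x_1,\ldots,x_R)$.
\end{algorithmic}
\end{algorithm}

The algorithm is used only in the analysis, so its running time is irrelevant. The next proposition is proved in Appendix~\ref{app:b}.
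\begin{proposition}\label{prop:steer}
Let $G$ be $(\tau\beta,\gamma)$-expanding and $\nu(B)\ge\eps$. Suppose that the samples and hints are independent and uniformly distributed. Then, with probability at least $1-3\eps/4$, Algorithm~\ref{alg} outputs an element of $B$ after reading at most $R'$ samples.
\end{proposition}
On the event in Proposition~\ref{prop:steer}, the output satisfies~\eqref{eq:adj}, so $((v_1,\ldots,v_{R'}),w)$ is a neighbor of $B$ in $G^+$. This vertex is uniformly distributed on $U^+$. Hence, $\nu(N(B))\ge1-\eps$, which proves Theorem~\ref{thm:amp}(b).

Note that $k$ does not depend on $\beta$. This allows us to fix $\gamma$ and $\tau$ first and only then invoke Fact~\ref{fact:KS}.
\begin{corollary}\label{cor:graph}
For all constants $\eps,\eta>0$, there is a reduction, running in time $2^{O(m^\eta)}$, that maps a SAT instance of size $m$ to a bipartite graph with at least $1/\eps$ left vertices. The graph is $\eps$-tight if the instance is satisfiable and $(\eps,\eps)$-expanding otherwise.
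\end{corollary}
\begin{proof}
Decrease $\eps$ so that $1/\eps$ is an integer greater than one. Apply Fact~\ref{fact:KS} with $\tau,\gamma$ from~\eqref{eq:par}, and then apply Theorem~\ref{thm:amp}. The second step is polynomial with an exponent that depends only on $\eps$ and $\beta$, so the total time is still $2^{O(m^\eta)}$.
\end{proof}

\section{The Threshold for Robust Subspace Recovery}\label{sec:rsr}
We first recall why the problem is easy above the threshold. The following is essentially the matroid argument of~\cite{HM13}.
\begin{proposition}\label{prop:easy}
Let $\bm Y\in\mathbb Q^{n\times p}$ with $p>n$, and suppose that some subspace of dimension $d$ contains more than $(d/n)p$ columns. Then, in deterministic polynomial time, one can find a subspace of some dimension $d'<n$ that contains more than $(d'/n)p$ columns, as well as $n$ linearly dependent columns.
\end{proposition}
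\begin{proof}
The function $T\mapsto p\cdot\rank(\bm Y_T)-n|T|$ on sets of columns is submodular and is negative on the set of inliers. A minimizer $T$ can be found in polynomial time~\cite{Sch00}. Its rank $d'$ satisfies $d'<n|T|/p\le\min\{n,|T|\}$. Thus, the span of $\bm Y_T$ is the required subspace, and any $d'+1\le n$ columns in $T$ are dependent.
\end{proof}

Our main theorem shows that just below the threshold, no linear dependence can be detected at all.
\begin{theorem}\label{thm:main}
Fix $\eps>0$ and an integer $K\ge2$. Under Hypothesis~\ref{hyp}, no quasi-polynomial-time algorithm, given $\bm Y\in\mathbb Z^{n\times p}$ with $p=Kn$ and $n\ge1/\eps$, distinguishes between the following two cases:
\begin{enumerate}
\item[(i)] for every $d\in\{0,\ldots,n\}$, some subspace of dimension $d$ contains at least $(d/n-\eps)p$ columns;
\item[(ii)] the columns are in general position.
\end{enumerate}
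\end{theorem}
The proof is in Appendix~\ref{app:main}. It assigns a random vector to each right vertex of the graph in Corollary~\ref{cor:graph}. Each data point is then a random combination of the vectors adjacent to a left vertex, together with a small pool of vectors shared by all points.

Case (i) holds for all dimensions at once, so one family of instances serves every ratio $d/n$. Together with Proposition~\ref{prop:easy}, this locates the threshold.
\begin{corollary}\label{cor:sharp}
Fix $\delta\in(0,1)$, an integer $K\ge2$, and $\alpha\in(\delta/K,1]$. Suppose that $\bm Y\in\mathbb Q^{n\times p}$, with $p=Kn$, is promised to have at least $\alpha p$ columns in a subspace of dimension $d=\lfloor\delta n\rfloor$. Consider the task of finding a nonzero vector $\bm x$ that is orthogonal to at least $n$ columns.
\begin{enumerate}
\item[(a)] If $\alpha>\delta$, then the task can be solved in polynomial time.
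\item[(b)] If $\alpha<\delta$, then under Hypothesis~\ref{hyp} it cannot be solved in quasi-polynomial time. The same holds for the task of finding any proper subspace that contains more columns than its dimension.
\end{enumerate}
\end{corollary}
\begin{proof}
A nonzero vector orthogonal to $n$ given columns exists if and only if they are linearly dependent, and it can then be computed by Gaussian elimination. A proper subspace with more columns than its dimension yields $n$ dependent columns. In particular, both tasks have a solution under the promise, because $\alpha p>d$.

Part (a) now follows from Proposition~\ref{prop:easy}. For part (b), apply Theorem~\ref{thm:main} with $\eps=(\delta-\alpha)/2$. In case (i), the promise holds, because $d/n-\eps\ge\delta-2\eps=\alpha$. In case (ii), neither task has a solution. Running the algorithm within its time bound and checking its output therefore distinguishes the two cases.
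\end{proof}

The vector sought in Corollary~\ref{cor:sharp} is a very weak solution of~\eqref{eq:l0}, since any dataset admits a unit vector orthogonal to $n-1$ of its points. As an example, take $d=0.99n$ and $p=1000n$. An outlier fraction of $0.9\%$ can be handled in polynomial time. With an outlier fraction of $1.1\%$, no efficient method can always improve on this trivial solution by even one point. This applies to DPCP with any solver and any initialization, as well as to reweighted least squares, Tyler's estimator, and convex relaxations. Guarantees for these methods below the threshold~\eqref{eq:thr} must therefore use more than the number of inliers.

\section{Extension to Bicliques and Scheduling}\label{sec:ext}
Corollary~\ref{cor:graph} supplies the graph structure that Bansal and Khot~\cite{BK09} obtain from a strengthened Unique Games Conjecture. Their reduction to scheduling therefore applies, and we include it for completeness.
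\begin{corollary}\label{cor:ext}
Fix $\eps>0$. Under Hypothesis~\ref{hyp}, no quasi-polynomial-time algorithm can
\begin{enumerate}
\item[(a)] distinguish bipartite graphs that have a biclique containing a fraction $1/2-\eps$ of each side from those in which no biclique contains more than a fraction $\eps$ of each side; or
\item[(b)] approximate, within a factor $2-\eps$, the minimum weighted sum of completion times on one machine with precedence constraints.
\end{enumerate}
\end{corollary}
\begin{proof}
Take the graph from Corollary~\ref{cor:graph} with a sufficiently small parameter $\eps'\le\eps$, and denote its sides by $V$ and $U$. As in Appendix~\ref{app:main}, a quasi-polynomial-time algorithm that distinguishes its two cases contradicts Hypothesis~\ref{hyp}.

For (a), pass to the bipartite complement. In the tight case, the first $\lfloor|V|/2\rfloor$ left vertices and their non-neighbors form the required biclique. In the expanding case, a left set of density greater than $\eps$ has non-neighbors of density at most $\eps$.

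For (b), make each $u\in U$ a job of length $1/|U|$ and weight $0$, and each $z\in V$ a job of length $0$ and weight $1/|V|$. Require $u$ to precede $z$ whenever they are adjacent. In the tight case, the $j$-th left job can be completed by time $j/|V|+\eps'$ for all $j$, which gives a cost of at most $1/2+2\eps'$. In the expanding case, the first $\lceil\eps'|V|\rceil$ left jobs to be completed have predecessors of total length at least $1-\eps'$. Hence, at least $(1-\eps')|V|$ left jobs finish at time $1-\eps'$ or later, and the cost is at least $(1-\eps')^2$. The ratio of the two bounds tends to $2$ as $\eps'\to0$.
\end{proof}
The factor in (b) matches the $2$-approximation algorithm of~\cite{HSSW97}.

\section{Conclusions}\label{sec:conc}
We showed that the inlier fraction $d/n$ separates the tractable and intractable regimes of RSR for every fixed relative dimension, assuming only that NP has no randomized subexponential-time algorithms.

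Three questions are left open. First, we do not prove NP-hardness. The only superpolynomial step is Fact~\ref{fact:KS}, so a polynomial-time version of that reduction would give hardness under $\mathrm{NP}\neq\mathrm{RP}$. Second, our positive instances contain many nearly dense subspaces. As with the hardness result of~\cite{HM13}, we do not show that the lower bound persists when the data are promised to be in general position apart from a single inlier subspace. Third, the ratios $d/n$ and $p/n$ are fixed, so our results do not determine the threshold for subspaces of constant codimension.

\appendix
\section*{Appendix}

\section{Proof of Theorem~\ref{thm:amp}(a)}\label{app:a}
Let $S^*=\{z_1,\ldots,z_s\}\subseteq V$ satisfy $\nu(S^*)\ge\beta$ and $\nu(N(S^*))\le\gamma$. For $0\le j\le s$, let $A_j\subseteq V^R$ consist of the tuples with at least one entry in $\{z_1,\ldots,z_j\}$. Then, $\emptyset=A_0\subseteq\cdots\subseteq A_s$ and
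\[
\nu(A_j)=1-u_j,\qquad\text{where } u_j=(1-j/|V|)^R.
\]
By~\eqref{eq:adj}, every neighbor of $A_j$ has a sample in $\{z_1,\ldots,z_j\}$ or a hint in $N(S^*)$. Since $R'=(1+\eps)R$, it follows that
\begin{equation}\label{eq:NA}
\nu(N(A_j))\le1-u_j^{1+\eps}+k\gamma\le\nu(A_j)+\frac{\eps}{e}+\frac{\eps}{4}.
\end{equation}
The last step uses $u(1-u^\eps)\le\eps u\ln(1/u)\le\eps/e$ for $u\in(0,1]$; the bound is trivial for $u=0$.

Order $V^R$ so that each $A_j$ is an initial segment, and let $S$ be any initial segment. If $S\supseteq A_s$, then
\[
\nu(S)\ge1-e^{-R\beta}\ge1-e^{-1/\eps}\ge1-\eps,
\]
so $\nu(N(S))\le\nu(S)+\eps$ holds trivially. Otherwise, $A_{j-1}\subseteq S\subseteq A_j$ for some $j\ge1$. Every tuple in $A_j\setminus A_{j-1}$ contains $z_j$, so $\nu(A_j)-\nu(S)\le R/|V|\le\eps/4$. By~\eqref{eq:NA},
\[
\nu(N(S))\le\nu(S)+\left(\frac14+\frac1e+\frac14\right)\eps\le\nu(S)+\eps.
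\]
Hence, $G^+$ is $\eps$-tight.\qed

\section{Proof of Proposition~\ref{prop:steer}}\label{app:b}
We run Algorithm~\ref{alg} on an infinite sequence of samples. Put $\kappa=\Lambda\tau\beta$. By~\eqref{eq:par} and $R\beta\le2/\eps$, we have
\begin{equation}\label{eq:kappa}
R\kappa\le\frac{2\Lambda\tau}{\eps}=\theta.
\end{equation}
Let $\Phi_i=(1+\theta)^b/M(x_1,\ldots,x_i)$, where $b$ has its value at the end of iteration $i$. If the algorithm fails in line~\ref{line:hint}, we set $\Phi_i=\Phi_{i-1}$, and after any failure we keep the sequence constant.

\paragraph{The algorithm is well defined.}
We have $\Phi_0=1/\nu(B)\le1/\eps\le\Lambda$. By line~\ref{line:pot}, $\Phi_{i-1}\le\Lambda$ whenever iteration $i$ is started. Since $M\le1$, at that moment
\begin{equation}\label{eq:inv}
M(x_1,\ldots,x_{i-1})\ge1/\Lambda,\qquad(1+\theta)^b\le\Lambda.
\end{equation}
The second inequality gives $b\le k-1$, so an unused hint is available. The first gives $0\le\rho\le\Lambda$. By the definition of $M$, we also have $\E_z[\rho(z)]=1$ for $z$ uniform on $V$.

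Suppose that line~\ref{line:sample} is executed, so that $\nu(Z)<\tau\beta$. Put $\bar\rho=\min\{\rho,1+\theta\}$. Since $\bar\rho=\rho$ outside $Z$,
\begin{equation}\label{eq:mass}
\E_z[\bar\rho(z)]\ge1-\Lambda\,\nu(Z)\ge1-\kappa.
\end{equation}
Therefore, conditionally on the past, each sample that is read is accepted with probability
\begin{equation}\label{eq:acc}
\frac{\E_z[\bar\rho(z)]}{1+\theta}\ge\frac{1-\kappa}{1+\theta}\ge1-2\theta.
\end{equation}
In particular, line~\ref{line:sample} terminates almost surely. Both branches choose a vertex with $\rho(x_i)>0$, so $M$ stays positive. We now bound the probabilities of three bad events.

\paragraph{Failure in line~\ref{line:hint}.}
When a hint is used, it is uniform on $U$ and independent of the set $Z$, which is determined by the past. Since $\nu(Z)\ge\tau\beta$ and $G$ is $(\tau\beta,\gamma)$-expanding, the hint has no neighbor in $Z$ with probability at most $\gamma$. At most $k$ hints are used, so this failure has probability at most $k\gamma=\eps/4$.

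\paragraph{Failure in line~\ref{line:pot}.}
Condition on everything that happens before iteration $i$. If line~\ref{line:hint} is executed successfully, then
\[
\Phi_i=\Phi_{i-1}\cdot\frac{1+\theta}{\rho(x_i)}\le\Phi_{i-1}.
\]
If line~\ref{line:sample} is executed, then $x_i$ is distributed proportionally to $\bar\rho$, and $\Phi_i=\Phi_{i-1}/\rho(x_i)$. By~\eqref{eq:mass},
\[
\E\left[\frac1{\rho(x_i)}\right]
=\frac{\E_z\left[\mathbf 1_{\{\rho(z)>0\}}\,\bar\rho(z)/\rho(z)\right]}{\E_z[\bar\rho(z)]}
\le\frac1{1-\kappa}.
\]
In the remaining cases, $\Phi_i=\Phi_{i-1}$. Thus, $\E[\Phi_i]\le\E[\Phi_{i-1}]/(1-\kappa)$ for all $i$. By~\eqref{eq:kappa}, we have $(1-\kappa)^R\ge1-\theta\ge1/2$, and so $\E[\Phi_R]\le2/\eps$. A failure in line~\ref{line:pot} implies $\Phi_R>\Lambda$. By Markov's inequality, its probability is at most $2/(\eps\Lambda)=\eps/4$.

\paragraph{Reading more than $R'$ samples.}
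At most $R$ samples are ever accepted. Hence, if more than $R'$ are read, then at least $R'-R=\eps R$ of the first $R'$ are rejected. By~\eqref{eq:acc}, the expected number of samples among the first $R'$ that are read and rejected is at most $2\theta R'\le4\theta R$. By Markov's inequality, this event has probability at most $4\theta/\eps=\eps/4$.

\medskip
With probability at least $1-3\eps/4$, none of the three events occurs. The algorithm then outputs a tuple with $M(x_1,\ldots,x_R)>0$, which means that $x\in B$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}
Choose $\eps'\le\eps/(K+2)$ such that $1/\eps'$ is an integer. Given a SAT instance of size $m$, apply Corollary~\ref{cor:graph} with parameter $\eps'$ and an exponent $\eta'>0$ to be fixed below. Let $V$ and $U$ be the sides of the resulting graph, and put
\[
n=|V||U|/\eps',\qquad p=Kn.
\]
Replace each left vertex by $p/|V|$ copies and each right vertex by $n/|U|$ copies. This gives a graph $H$ whose sides we identify with $\{1,\ldots,p\}$ and $\{1,\ldots,n\}$.

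If the SAT instance is unsatisfiable, then $H$ is $(\eps',\eps')$-expanding. If it is satisfiable, then $H$ is $2\eps'$-tight. To see the latter, list the copies of each left vertex consecutively. Any initial segment can then be completed to a union of full groups of copies by adding density at most $1/|V|\le\eps'$.

Next, add a set $P$ of $\eps'p$ new right vertices, each adjacent to all left vertices. For a left set $T$, write $\Gamma(T)=N(T)\cup P$, where $N$ refers to $H$. Choose a vector $\bm a_u\in\mathbb Z^n$ for every right vertex $u$, including those in $P$, and a coefficient $c_{uj}\in\mathbb Z$ for every $j$ and every $u\in\Gamma(\{j\})$. All entries and coefficients are independent and uniform on $\{1,\ldots,20n2^p\}$. Define
\[
\bm y_j=\sum_{u\in\Gamma(\{j\})}c_{uj}\,\bm a_u,\qquad j=1,\ldots,p.
\]
The matrix $\bm Y=[\bm y_1,\ldots,\bm y_p]$ has entries of $O(p)$ bits and is computed in time polynomial in $n$.

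\paragraph{Satisfiable instances.}
Fix $d\in\{0,\ldots,n\}$ and put $s=K\bigl(d-(K+2)\eps'n\bigr)$. This is an integer with $s\le p$ and $s/p\ge d/n-\eps$. If $s\le0$, there is nothing to prove. Otherwise, let $T$ be the initial segment of length $s$ in the tight ordering. The points $\bm y_j$ with $j\in T$ lie in the span of $\{\bm a_u\mid u\in\Gamma(T)\}$, and
\[
|\Gamma(T)|\le\left(\frac sp+2\eps'\right)n+K\eps'n=d.
\]
Enlarging this span to dimension $d$ shows that case (i) holds for every outcome of the random choices.

\paragraph{Unsatisfiable instances.}
Let $T$ be a set of $n$ left vertices, and let $T'\subseteq T$ be nonempty. If $|T'|\le\eps'p$, then $|\Gamma(T')|\ge|P|\ge|T'|$. Otherwise, the expansion of $H$ gives
\[
|\Gamma(T')|\ge(1-\eps')n+K\eps'n\ge n\ge|T'|.
\]
By Hall's theorem, there is an injective map $j\mapsto u(j)\in\Gamma(\{j\})$ on $T$.

View $\det\bm Y_T$ as a polynomial of degree at most $2n$ in the entries of the $\bm a_u$ and the coefficients $c_{uj}$. This polynomial is not identically zero. Indeed, it equals $\pm1$ when the vectors $\bm a_{u(j)}$ are the standard basis vectors, the coefficients $c_{u(j)j}$ equal one, and all other coefficients vanish. By the Schwartz--Zippel lemma, $\det\bm Y_T=0$ with probability at most $2n/(20n2^p)$. A union bound over the at most $2^p$ sets $T$ shows that case (ii) holds with probability at least $9/10$.

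\paragraph{Running time.}
Suppose that some algorithm distinguishes (i) from (ii) in time $2^{(\log s)^c}$ on inputs of $s$ bits, where $c\ge1$. By repetition, we may assume that its error probability is at most $1/10$. The matrix $\bm Y$ is computed in time $2^{O(m^{\eta'})}$, so we can decide SAT in time $2^{O(m^{c\eta'})}$ with error probability at most $1/5$. Taking $\eta'=\eta/(2c)$, with $\eta$ as in Hypothesis~\ref{hyp}, gives a contradiction.\qed

\end{document}
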